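\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Int}{int}

\begin{document}
\title[Pseudo-arcs in smooth dynamics]{The pseudo-arc is a weakly mixing attractor of a smooth planar diffeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider smooth and holomorphic maps of the plane which are limits of conjugates of rotations. For every Liouville rotation number we show that, for the generic such area-preserving diffeomorphism of the disc, every invariant continuum in the open disc other than the fixed point is a pseudo-arc. We construct $C^\infty$ diffeomorphisms with a pseudo-arc attractor of positive area, on which Lebesgue measure is a weakly mixing physical measure with full support. The irrational rotation numbers which can occur are exactly the Liouville numbers, and the entropy is necessarily zero. We also construct holomorphic maps with a Cremer point whose hedgehog is a pseudo-arc.
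\end{abstract}

\maketitle

\section{Introduction}

The study of hereditarily indecomposable continua in differentiable dynamics goes back to an example of Handel. A \emph{continuum} is a nonempty compact connected metric space. It is \emph{hereditarily indecomposable} if any two of its subcontinua are disjoint or nested. It is \emph{arc-like} if for each $\eps>0$ it maps continuously onto an arc with all fibers of diameter less than $\eps$. In 1951 Bing showed that up to homeomorphism there is only one nondegenerate continuum with both properties, the \emph{pseudo-arc}, and that the generic plane continuum is a pseudo-arc \cite{Bi}. In 1982 Handel realized its circle-like relative, the pseudo-circle, as a minimal attractor of a $C^\infty$ planar diffeomorphism \cite{Ha}. Later pseudo-circles were found in other smooth systems by Herman \cite{He} and by Kennedy and Yorke \cite{KY}, and as boundaries of Siegel discs by Ch\'eritat \cite{Ch}.

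For the pseudo-arc itself there is no circle to rotate along, and recurrent dynamics on it has come from topological constructions. Transitive homeomorphisms of positive entropy were found by Kennedy \cite{Ke} and by Minc and Transue \cite{MT}, and Boro\'nski, \v Cin\v c and Oprocha realized every value of the entropy by some homeomorphism \cite{BCO}. \v Cin\v c and Oprocha proved that the inverse limit of the generic Lebesgue measure-preserving interval map is a pseudo-arc \cite{CO}. Using the method of Barge and Martin \cite{BM}, they turned these inverse limits into attractors of planar homeomorphisms. Bobok, \v Cin\v c, Oprocha and Troubetzkoy then showed that the weakly mixing physical measures of these attractors have zero entropy \cite{BCOT}. However, the topological entropy of the same attractors is infinite, so none of them can belong to a diffeomorphism.

We ask whether a pseudo-arc can be a transitive attractor of a smooth system at all. It can, with the same measure-theoretic features as in \cite{BCOT}, and in a classical space of smooth maps pseudo-arcs are even typical. We know of no earlier transitive pseudo-arc for a diffeomorphism, nor of an earlier transitive homeomorphism of the pseudo-arc with zero entropy.

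Let $\D\subset\C$ be the closed unit disc, let $\lambda$ be Lebesgue measure normalized by $\lambda(\D)=1$, and let $R_t(z):=e^{2\pi it}z$. Write $\|t\|$ for the distance from $t$ to $\Z$. An irrational $\alpha$ is \emph{Liouville} if $\liminf_{q\to\infty}q^k\|q\alpha\|=0$ for every $k$, and \emph{Diophantine} otherwise. A set $K$ is \emph{invariant} if $f(K)=K$, and $f$ is \emph{transitive} on $K$ if some forward orbit is dense in $K$.

Denote by $\A_\alpha$ the closure in $\mathrm{Diff}^\infty(\D)$ of the maps $HR_\alpha H^{-1}$, where $H$ is a diffeomorphism of $\D$ preserving $\lambda$, the orientation and the origin. This is the Baire space underlying the constructions of Anosov and Katok \cite{AK,FH}. For Liouville $\alpha$ its generic element is weakly mixing \cite{FS}. Our first result describes the invariant continua of the generic element.

\begin{theorem}\label{thm1}
Let $\alpha$ be Liouville. For every $f$ in a dense $G_\delta$ subset of $\A_\alpha$ the following two assertions hold.
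\begin{enumerate}
\item Every invariant continuum $K\ne\{0\}$ in $\Int\D$ is a pseudo-arc containing $0$, and $f$ is transitive on $K$.
\item These pseudo-arcs are totally ordered by inclusion, their union is dense in $\D$, and for each $r\in(0,1)$ one of them satisfies $\max_{z\in K}|z|=r$.
\end{enumerate}
\end{theorem}

A compact set $\Lambda$ is an \emph{attractor} of $F$ if it has a compact neighborhood $U$ with $F(U)\subset\Int U$ and $\Lambda=\bigcap_{k\ge0}F^k(U)$. The \emph{basin} of a measure $\mu$ is the set of $x$ for which the measures
\begin{equation*}
E_L(F,x):=\frac1L\sum_{k=0}^{L-1}\delta_{F^k(x)}
\end{equation*}
converge weakly to $\mu$. The measure is \emph{physical} if its basin has positive area.

\begin{theorem}\label{thm2}
Let $\alpha$ be Liouville and $\eps>0$. There are a $C^\infty$ diffeomorphism $F$ of the plane, equal to $R_\alpha$ outside $\D$ and arbitrarily $C^\infty$-close to $R_\alpha$, and a pseudo-arc $\Lambda\subset\Int\D$ such that:
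\begin{enumerate}
\item $\Lambda$ is an attractor of $F$ which attracts every point of $\Int\D$. It contains the fixed point $0$, and $DF(0)=R_\alpha$.
\item $\lambda(\Lambda)>1-\eps$. The normalized restriction $\mu$ of $\lambda$ to $\Lambda$ is invariant and weakly mixing, and its support is $\Lambda$.
\item $\mu$ and $\delta_0$ are the only ergodic measures of $F|_\Lambda$. In particular, $0$ is the only periodic point.
\item The basin of $\mu$ contains every point of $\Int\D\setminus\Lambda$ and $\lambda$-almost every point of $\Lambda$.
\end{enumerate}
\end{theorem}

P\'erez-Marco showed that a non-linearizable holomorphic germ with multiplier $e^{2\pi i\alpha}$, $\alpha$ irrational, has nondegenerate invariant continua through its fixed point, the \emph{hedgehogs} \cite{PM}. Biswas constructed hedgehogs of positive area \cite{Bis}. Pseudo-arcs were found by Rempe in transcendental dynamics, as unbounded components of Julia sets with $\infty$ added \cite{Re}. We show that they also occur as hedgehogs, so a hedgehog need not contain any arc.

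\begin{theorem}\label{thm3}
For every $\alpha$ in a residual set of irrational numbers and every $\eps>0$ there are an injective holomorphic map $f\colon\{|z|<2\}\to\C$ with
\begin{equation*}
f(0)=0,\qquad f'(0)=e^{2\pi i\alpha},\qquad |f-R_\alpha|<\eps,
\end{equation*}
and an invariant pseudo-arc $\Lambda\subset\D$ with $0\in\Lambda$ and $\lambda(\Lambda)>1-\eps$, on which $f$ is transitive. Every invariant continuum through $0$ either contains $\Lambda$ or is contained in $\Lambda$. Consequently $f$ is not linearizable, and all its sufficiently small hedgehogs are pseudo-arcs.
\end{theorem}

Combining Theorem \ref{thm2} with known results shows that neither its arithmetic hypothesis nor the entropy of its attractor can be improved.

\begin{corollary}\label{cor}
\begin{enumerate}
\item If an attractor of a $C^{1+\beta}$ diffeomorphism, $\beta>0$, contains no arc, then it has zero topological entropy. This applies to $\Lambda$ in Theorem \ref{thm2}.
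\item An irrational $\alpha$ is Liouville if and only if some $C^\infty$ planar diffeomorphism has a transitive pseudo-arc attractor containing a fixed point with eigenvalues $e^{\pm2\pi i\alpha}$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) This is a standard argument. Suppose that the entropy is positive. By the variational principle and Ruelle's inequality \cite{Ru1}, the attractor $\Lambda$ carries an ergodic measure with a positive Lyapunov exponent. By the unstable manifold theorem \cite{Ru2}, some $x\in\Lambda$ lies on an arc whose points $y$ satisfy $d(F^{-k}x,F^{-k}y)\to0$. For such $y$ we have $F^{-k}y\in U$ for all large $k$, so $y\in\Lambda$. Thus $\Lambda$ contains an arc.

(2) One implication is Theorem \ref{thm2}. For the other we use Herman's last geometric theorem \cite{FKr}, which is local in nature. It says that a Diophantine elliptic fixed point $p$ of a $C^\infty$ diffeomorphism is surrounded by arbitrarily small invariant circles, provided that every small Jordan curve around $p$ meets its image. If a small curve around $p$ misses its image, then the disc it bounds is mapped into itself by $F$ or by $F^{-1}$. So for Diophantine $\alpha$ there are, in either case, arbitrarily small discs around $p$ which are mapped into themselves by $F$ or by $F^{-1}$. This is impossible, since a dense forward orbit in a nondegenerate continuum through $p$ enters and leaves such a disc infinitely often.
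\end{proof}

Our proofs use the conjugation method of \cite{AK}, in the Baire category form of \cite{FH}. Nesting crooked invariant regions is the idea of Handel \cite{Ha}. Lewis constructed, for each $q$, a pseudo-arc invariant under a planar rotation of order $q$ \cite{Le}, and winding the legs of a star to make it arc-like is in the spirit of his construction. The new ingredient is Proposition \ref{snake}. It shows that a single twist and a single pattern make a disc almost arc-like and crooked for all large orders $q$ simultaneously. The cost is therefore polynomial in $q$, which is what allows every Liouville number. The rotated rectangles of Section \ref{sec3} follow \cite{FKa,FS}, and the use of Runge's theorem in Section \ref{sec5} is due to Ch\'eritat \cite{Ch}.

The article is organized as follows. Section \ref{sec2} contains the geometric construction and the proof of Theorem \ref{thm1}. In Section \ref{sec3} we build the conjugacies which control invariant measures. Theorems \ref{thm2} and \ref{thm3} are proved in Sections \ref{sec4} and \ref{sec5}. In Section \ref{sec6} we deduce that pseudo-arc attractors are locally dense among surface diffeomorphisms.

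\section{Proof of Theorem \ref{thm1}}\label{sec2}

A path $c\colon[0,1]\to Z$ in a metric space is \emph{$\eps$-crooked} if there are $s\le t$ with
\begin{equation*}
d(c(s),c(1))<\eps\quad\text{and}\quad d(c(t),c(0))<\eps.
\end{equation*}
This property is unchanged by reversing the path. We call a compact set $U\subset\C$ an \emph{$\eps$-snake} if
\begin{itemize}
\item[(S1)] some continuous function $U\to\R$ has all fibers of diameter less than $\eps$, and
\item[(S2)] every path in $U$ is $\eps$-crooked.
\end{itemize}
A compact subset of an $\eps$-snake is an $\eps$-snake. If $H$ is a homeomorphism defined on a compact set $C$ and $\eps'$ is small enough, then by uniform continuity $H$ maps $\eps'$-snakes in $C$ to $\eps$-snakes.

\begin{lemma}\label{top}
\begin{enumerate}
\item If a closed Jordan disc is an $\eps$-snake, then each of its points is at distance less than $\eps$ from its boundary.
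\item If a nondegenerate plane continuum lies in the interior of an $\eps$-snake for every $\eps>0$, then it is a pseudo-arc.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise the disc contains a round circle of radius $\eps$. Every continuous real function on a circle takes equal values at two antipodal points, which contradicts (S1).

(2) The continuum is arc-like by (S1). Suppose that it has intersecting subcontinua $A,B$ and points $a\in A\setminus B$, $b\in B\setminus A$. Choose $\eps$ so that $d(a,B)$ and $d(b,A)$ exceed $2\eps$. Open connected plane sets are path connected. Hence the $\eps$-snake contains a path $c$ from $a$ to $b$ whose first half is within $\eps$ of $A$ and whose second half is within $\eps$ of $B$. Take $s\le t$ as in (S2). Since $c(s)$ is within $\eps$ of $b$, the time $s$ belongs to the second half, and so does $t$. Thus $c(t)$ is within $\eps$ of both $a$ and $B$, a contradiction. Now apply Bing's theorem \cite{Bi}.
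\end{proof}

We use the coordinates $z=\sqrt u\,e^{2\pi i\theta}$, $\theta\in\T:=\R/\Z$, in which $d\lambda=d\theta\,du$. Put $D(a):=\{u\le a\}$, so that $\lambda(D(a))=a$. The \emph{twist}
\begin{equation*}
T_N(\theta,u):=(\theta+Nu,u)
\end{equation*}
is an area-preserving diffeomorphism of the plane which commutes with all rotations.

For $0<a\le1$ let $\G(a)$ be the group of area-preserving $C^\infty$ diffeomorphisms of the plane with compact support in $\{0<u<a\}$. We use two standard consequences of the isotopy extension theorem and Moser's theorem \cite{Mo}.
\begin{itemize}
\item[(F1)] If $V\subset\Int D(a)$ is a smooth closed Jordan disc with $0\in\Int V$, then $V=g(D(\lambda(V)))$ for some $g\in\G(a)$.
\item[(F2)] For each $\delta\in(0,1/2)$ there is a compactly supported area-preserving diffeomorphism of $(0,1)^2$ which equals $(x,y)\mapsto(1-y,x)$ on $[\delta,1-\delta]^2$.
\end{itemize}

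Write $g\in\G(a)$ as $g(\theta,u)=(\theta+A(\theta,u),B(\theta,u))$, where $A$ is real-valued and vanishes for $u\ge a$. Its lift under the covering $p_q(\theta,u):=(q\theta,u)$ is
\begin{equation}\label{lift}
g_q(\theta,u):=\Bigl(\theta+\frac1qA(q\theta,u),\,B(q\theta,u)\Bigr).
\end{equation}
This area-preserving diffeomorphism commutes with $R_{1/q}$. It is a rotation near $0$ and the identity outside $D(a)$.

\begin{lemma}\label{liou}
For $g\in\G(a)$ and $k\ge0$ there is $C>0$ such that
\begin{equation*}
\|g_qR_\alpha g_q^{-1}-R_\alpha\|_{C^k}\le Cq^k\|q\alpha\|\quad\text{for all }q\ge1.
\end{equation*}
Consequently, let $\alpha$ be Liouville, and let $H$ and $N$ be fixed. Then there are arbitrarily large $q$ for which $(HT_Ng_q)R_\alpha(HT_Ng_q)^{-1}$ is arbitrarily $C^\infty$-close to $HR_\alpha H^{-1}$.
\end{lemma}

\begin{proof}
We can write
\begin{equation*}
gR_\beta g^{-1}(\theta,u)=(\theta+\beta+A_\beta(\theta,u),\,u+B_\beta(\theta,u)).
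\end{equation*}
The functions $A_\beta,B_\beta$ are smooth in $(\beta,\theta,u)$, are supported in a fixed compact annulus, and vanish for $\beta=0$. So their $C^k$ norms are $O(|\beta|)$. Take $\beta\in q\alpha+\Z$ with $|\beta|=\|q\alpha\|$. Then
\begin{equation*}
g_qR_\alpha g_q^{-1}(\theta,u)=\Bigl(\theta+\alpha+\frac1qA_\beta(q\theta,u),\,u+B_\beta(q\theta,u)\Bigr),
\end{equation*}
because both sides are lifts of $gR_\beta g^{-1}$ and agree for $u\ge a$. This gives the estimate. The last statement follows since $T_N$ commutes with $R_\alpha$.
\end{proof}

\begin{proposition}\label{snake}
Let $0<b<a\le1$ and $\eps>0$. There are $N$ and $g\in\G(a)$ such that $T_Ng_q(D(b))$ is an $\eps$-snake for all sufficiently large $q$.
\end{proposition}

\begin{proof}
The idea is that a disc slit along a tight spiral satisfies (S1). Any number of thin legs can run side by side between the turns of the slit, and the same crooked pattern serves for all of them.

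{\bf I. A choice of $N$.} Take $N$ with $3/\sqrt N<\eps/4$, and consider the spiral $\gamma(s):=\sqrt{s/N}\,e^{2\pi is}$. Representing $\theta$ in $[0,1)$, put
\begin{equation*}
\tau(\theta,u):=\max\{2,\theta+Nu\}.
\end{equation*}
Thus $\tau=2$ on $\{u<1/N\}$, where we include the origin. We claim that
\begin{equation}\label{spiral}
|T_N(z)-\gamma(\tau(z))|\le3/\sqrt N\quad\text{for all }z.
\end{equation}
If $\theta+Nu\ge2$, the two points have the same argument, and their moduli $\sqrt u$ and $\sqrt{u+\theta/N}$ differ by at most $1/\sqrt N$. Otherwise both moduli are at most $\sqrt{2/N}$. This proves \eqref{spiral}.

Choose $\eta>0$ such that $|\gamma(s)-\gamma(s')|<\eps/2$ whenever $s,s'\in[0,N+1]$ and $|s-s'|<\eta$. Then choose $\delta>0$ with
\begin{equation*}
2\delta<1/N,\qquad 5N\delta<\eta/2,\qquad a-4\delta>b.
\end{equation*}

{\bf II. A choice of $g$.} There is a continuous surjection $\sigma$ from an interval $J\subset(1/4,3/4)$ onto $[\delta,a-\delta]$ such that $\sigma\circ c$ is $\delta$-crooked for every path $c$ in $J$. Such maps are classical \cite{Bi,MT}; for instance, one can rescale a suitable iterate of a generic Lebesgue measure-preserving interval map \cite{CO}. Passing to a minimal subinterval on which $\sigma$ is still onto, we may assume that $\sigma$ takes the value $\delta$ only at one endpoint of $J$.

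The union of $D(\delta)$ with the graph $\{(\theta,\sigma(\theta)):\theta\in J\}$ is then a disc with an arc attached at one point. It therefore has arbitrarily small neighborhoods which are smooth closed Jordan discs. Extend $\sigma$ by constants on both sides of $J$, which preserves its crookedness, and take such a neighborhood $V_0$ inside
\begin{equation*}
\{u<2\delta\}\cup\{1/4<\theta<3/4,\ |u-\sigma(\theta)|<\delta\}.
\end{equation*}

Next we enlarge the area. Cut $(0,1)\times(2\delta,a-\delta)$ into finitely many open horizontal bands of height at most $\delta$. Each band meets the graph, so it contains a small closed disc lying in $V_0$. Apply a diffeomorphism with compact support in the bands which expands each small disc over almost all of its band. This changes $u$ by at most $\delta$. The image $V$ of $V_0$ is a smooth closed Jordan disc in $\Int D(a)$ with the following properties:
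\begin{itemize}
\item[(i)] $0\in\Int V$ and $\lambda(V)>a-4\delta>b$,
\item[(ii)] $V\setminus D(2\delta)$ does not meet the ray $\{\theta=0\}$,
\item[(iii)] $u\circ c$ is $5\delta$-crooked for every path $c$ in $V\setminus D(2\delta)$.
\end{itemize}
Property (iii) holds because $u\circ c$ is uniformly $2\delta$-close to the composition of $\sigma$ with a path. Take $g$ from (F1). Then $g_q(D(b))$ is contained in $V_q:=p_q^{-1}(V)$.

{\bf III. Verification.} We show that $T_N(V_q)$ is an $\eps$-snake for all $q>2/\eta$. By (ii), the function $\tau$ is continuous on $V_q\cap\{u>2\delta\}$. It is constant on $\{u<1/N\}$, so it is continuous on all of $V_q$. By \eqref{spiral}, the function $\tau\circ T_N^{-1}$ satisfies (S1).

Let $c$ be a path in $V_q$. By \eqref{spiral} and the choice of $\eta$, the path $T_N\circ c$ is $\eps$-crooked as soon as $\tau\circ c$ is $\eta$-crooked. The latter is trivial if $\tau(c(0))=\tau(c(1))$. Reversing $c$ if necessary, we may therefore assume that $\tau(c(0))<\tau(c(1))$.

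Let $t_0$ be the last time at which $\tau(c(t_0))=\tau(c(0))$. For $t>t_0$ we have $\tau(c(t))>2$. Hence $u\ge1/N>2\delta$ along $c|_{[t_0,1]}$. By (ii) this part of the path stays in a single sector $j/q<\theta<(j+1)/q$, and along it
\begin{equation*}
0<\tau-Nu-j/q<1/q.
\end{equation*}
Applying (iii) to $p_q\circ c|_{[t_0,1]}$, we see that $\tau\circ c|_{[t_0,1]}$ is $(5N\delta+1/q)$-crooked, hence $\eta$-crooked. This path has the same initial and final values as $\tau\circ c$, so $\tau\circ c$ is $\eta$-crooked too.
\end{proof}

Below we use the following standard fact. A homeomorphism of a compact metric space without isolated points is transitive if it has an $\eps$-dense orbit for every $\eps>0$.

\begin{proof}[Proof of Theorem \ref{thm1}]
For $j\ge2$ let $Q_j$ be the set of $f\in\A_\alpha$ such that:
\begin{itemize}
\item[(a)] every invariant continuum $K\subset D(1-1/j)$ lies in the interior of a $1/j$-snake, is at distance less than $2/j$ from $0$, and contains an orbit which is $2/j$-dense in $K$;
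\item[(b)] every invariant continuum which contains $0$ and meets $\partial\D$ is $1/j$-dense in $\D$.
\end{itemize}
We claim that the interior of $Q_j$ is dense. Fix $b\in(1-1/j,1)$. By Proposition \ref{snake} with $a=1$ and by Lemma \ref{liou}, the maps $f=HR_\alpha H^{-1}$ for which $U:=H(D(b))$ is a $1/j$-snake are dense in $\A_\alpha$. We show that such a map $f$ is an interior point of $Q_j$.

Otherwise there are $f_i\to f$ and $f_i$-invariant continua $K_i$ which all violate (a) or all violate (b). We may assume that $K_i\to K$ in the Hausdorff metric. Then $K$ is an $f$-invariant continuum. Since $\alpha$ is irrational,
\begin{equation*}
K=H(\{v\le u\le w\})\quad\text{for some }v\le w.
\end{equation*}
In case (b) this gives $K=\D$, so $K_i$ is $1/j$-dense for large $i$, a contradiction.

In case (a) the curve $S:=H(\{u=w\})$ lies in $D(1-1/j)$, and so does the disc $H(D(w))$ which it bounds. Comparing areas gives $w<b$. Hence $K\subset\Int U$, and $K_i\subset\Int U$ for large $i$. By Lemma \ref{top}(1), every point of $H(D(w))$ is at distance less than $1/j$ from $S$. This applies to $0$ and to all points of $K$. Take $x_i\in K_i$ converging to a point of $S$. The $f$-orbit of that point is dense in $S$, so for large $i$ the $f_i$-orbit of $x_i$ is $2/j$-dense in $K_i$. Thus $K_i$ does not violate (a), and the claim is proved.

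Let $f\in\bigcap_j\Int Q_j$, and let $K\subset\Int\D$ be an invariant continuum. Property (a) applies to $K$ for all large $j$, so $0\in K$. If $K\ne\{0\}$, then $K$ is a pseudo-arc by Lemma \ref{top}(2), and $f$ is transitive on it. This proves (1).

The union of two such pseudo-arcs is an invariant continuum, hence a pseudo-arc, so one of them contains the other. For existence we use Birkhoff's argument. Write $f=\lim H_iR_\alpha H_i^{-1}$ and take the largest disc $H_i(D(w_i))$ contained in $\{|z|\le r\}$. A Hausdorff limit of these discs is an invariant continuum $K$ with $\max_K|z|=r$. Finally, the closure of the union of all these pseudo-arcs is an invariant continuum joining $0$ to $\partial\D$. By (b) it equals $\D$.
\end{proof}

\section{Constructions of equidistributing conjugacies}\label{sec3}

The next lemma uses conjugacies of the same form as Proposition \ref{snake}, so Lemma \ref{liou} applies to them as well.

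\begin{lemma}\label{equi}
Let $0<b<a\le1$ and $\eps>0$. Let $m$ be the normalized area on $D(a)$, and let $\mathcal F$ be a finite set of continuous functions on $D(a)$. There are $N$ and $g\in\G(a)$ such that for all sufficiently large $q$ the map $h:=T_Ng_q$ has the following properties.
\begin{enumerate}
\item For each $u\in[0,b]$ there is $c\in[0,1]$, with $c=0$ if $u=b$, such that for all $\varphi\in\mathcal F$
\begin{equation*}
\Bigl|\int_\T\varphi(h(\theta,u))\,d\theta-c\,\varphi(0)-(1-c)\,m(\varphi)\Bigr|<\eps.
\end{equation*}
\item For all $\varphi,\psi\in\mathcal F$
\begin{equation*}
\Bigl|\int(\varphi\circ h\circ R_{1/(2q)})\,(\psi\circ h)\,dm-m(\varphi)m(\psi)\Bigr|<\eps.
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\bar\varphi(u):=\int_\T\varphi(\theta,u)\,d\theta$ and
\begin{equation*}
I_N(v,w):=\int_\T\varphi(\theta+Nv,v)\,\psi(\theta+Nw,w)\,d\theta.
\end{equation*}
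As $N\to\infty$, the averages $a^{-1}\int_0^a\varphi(\theta+Nv,v)\,dv$ tend to $m(\varphi)$ uniformly in $\theta$. So we can fix $N$ such that the mean of $I_N$ over $[0,a]^2$ is within $\eps/2$ of $m(\varphi)m(\psi)$ for all $\varphi,\psi\in\mathcal F$.

For fixed $g$, formula \eqref{lift} gives
\begin{equation*}
h(\theta,u)=\bigl(\theta+NB(q\theta,u)+O(1/q),\,B(q\theta,u)\bigr).
\end{equation*}
The curves $\theta\mapsto(\theta,q\theta)$ equidistribute in $\T^2$ as $q\to\infty$. Hence the integrals in (1) and (2) converge, the first uniformly in $u$, to
\begin{equation}\label{limits}
\int_\T\bar\varphi(B(\theta,u))\,d\theta\quad\text{and}\quad\int I_N\bigl(B(\theta+\tfrac12,u),B(\theta,u)\bigr)\,dm.
\end{equation}
It remains to choose $g$ so that these two expressions are close to the required values.

Let $k$ be large. Cut $[0,1/2]$ into $k$ equal intervals and $[1/2,1]$ into $k^2$ equal intervals, and call all of them $J_1,\dots,J_r$. Let $x(\theta)\in[0,1]$ be the relative position of $\theta$ in its interval, and put $\delta:=1/(kr)$. On each rectangle $J_j\times[j\delta,a]$ let $g$ be the affinely rescaled copy of the map from (F2). Elsewhere let $g$ be the identity. Then $g\in\G(a)$, and for $\theta\in J_j$:
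\begin{itemize}
\item[(i)] if $u\le j\delta$, then $B(\theta,u)=u\le1/k$;
\item[(ii)] if $(j+1)\delta\le u\le(1-\delta)a$ and $x(\theta)\in[\delta,1-\delta]$, then
\begin{equation*}
|B(\theta,u)-a\,x(\theta)|\le1/k.
\end{equation*}
\end{itemize}

For large $k$ we have $2/k\le b\le(1-\delta)a$. Given $u\le b$, all indices $j$ but at most one satisfy the condition on $u$ in (i) or in (ii). If $u=b$, all of them satisfy the condition in (ii). Let $c$ be the total length of the intervals $J_j$ which fall under (i). Then the first expression in \eqref{limits} is $c\varphi(0)+(1-c)m(\varphi)+o(1)$ as $k\to\infty$, uniformly in $u\le b$.

For $\theta\in[0,1/2]$, the pair $(x(\theta),x(\theta+1/2))$ consists of the fractional parts of $2k\theta$ and $2k^2\theta$. For $\theta\in[1/2,1]$ the two entries are exchanged. So this pair equidistributes in $[0,1]^2$ as $k\to\infty$. The conditions in (ii) hold outside a set of $m$-measure $o(1)$. Hence the second expression in \eqref{limits} tends to the mean of $I_N$ over $[0,a]^2$. It suffices to fix a large $k$.
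\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec4}

Fix a sequence $(\varphi_i)$ which is dense in the unit ball of $C(\D)$. We metrize weak convergence of probability measures on $\D$ by
\begin{equation*}
d(\nu,\nu'):=\sum_i2^{-i}|\nu(\varphi_i)-\nu'(\varphi_i)|.
\end{equation*}
Fix also a countable base $(O_i)$ of the topology of the plane. We first construct an area-preserving map $f$ with the right dynamics on $\Lambda$. Then we change it outside $\Lambda$.

{\bf I. A choice of $f$.} Starting from $a_0=1$ and $H_0=\id$, we choose numbers $a_n\in(1-\eps/2,a_{n-1})$, all positive, and maps
\begin{equation*}
H_n:=H_{n-1}h_n,\qquad h_n=T_Ng_q,\quad g\in\G(a_{n-1}),
\end{equation*}
where $N,g,q$ depend on $n$. Put
\begin{equation*}
f_n:=H_nR_\alpha H_n^{-1},\qquad U_n:=H_n(D(a_n)),\qquad u_n:=u\circ H_n^{-1},
\end{equation*}
and let $\mu_n$ be the normalized area on $U_n$. Outside $D(a_{n-1})$ the map $h_n$ is a twist. Therefore $U_n\subset\Int U_{n-1}$, and
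\begin{equation}\label{outside}
f_n=f_{n-1}\quad\text{and}\quad u_n=u_{n-1}\quad\text{outside }U_{n-1}.
\end{equation}
Moreover $H_n(0)=0$ and $DH_n(0)$ is a rotation, so $Df_n(0)=R_\alpha$.

For odd $n$ we use Proposition \ref{snake}, with $a=a_{n-1}$ and $b=a_n$, to make $U_n$ a $1/n$-snake. For even $n$ we use Lemma \ref{equi} with the same $a,b$, with precision $1/n$, and with the functions $\varphi_i\circ H_{n-1}$, $i\le n$.

Since $\alpha$ is irrational, the Birkhoff averages of $R_\alpha$ converge uniformly to averages over circles, and the powers of $R_\alpha$ approximate every rotation. So for even $n$ there are integers $L_n,k_n\ge1$ with the following properties.
\begin{itemize}
\item[(A)] For every $x\in U_n$ there is $c\in[0,1]$, with $c=0$ if $x\in\partial U_n$, such that
\begin{equation*}
d\bigl(E_{L_n}(f_n,x),\,c\delta_0+(1-c)\mu_{n-1}\bigr)<2/n+2^{1-n}.
\end{equation*}
\item[(B)] For $i,j\le n$,
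\begin{equation*}
\Bigl|\int(\varphi_i\circ f_n^{k_n})\,\varphi_j\,d\mu_{n-1}-\mu_{n-1}(\varphi_i)\mu_{n-1}(\varphi_j)\Bigr|<2/n.
\end{equation*}
\end{itemize}

At each step we choose $a_n$ first, then $N$ and $g$, and finally $q$. The difference $a_{n-1}-a_n$ can be taken as small as we like. By Lemma \ref{liou}, so can the $C^\infty$ distance from $f_n$ to $f_{n-1}$. We make these so small that $f_n$ converges to an area-preserving diffeomorphism $f$ close to $R_\alpha$ and, with $a_\infty:=\lim a_n$:
\begin{itemize}
\item[(C)] for even $n$, statements (A) and (B) hold with $f$ in place of $f_n$, after adding $1/n$ to their right sides;
\item[(D)] $a_n-a_\infty<\lambda(O_i\cap U_n)$ whenever $i\le n$ and $O_i$ meets $U_n$.
\end{itemize}
Condition (D) can be met because an open set which meets a closed Jordan disc meets it in a set of positive area.

{\bf II. The dynamics on $\Lambda$.} Let $\Lambda:=\bigcap_nU_n$. This is a continuum of area $a_\infty>1-\eps$ which contains $0$. By Lemma \ref{top}(2) it is a pseudo-arc. By \eqref{outside} we have $f=f_n$ outside $U_n$. Hence $f(U_n)=U_n$ for all $n$, so $\Lambda$ and $\mu$ are invariant. Note that $\mu_n\to\mu$ in total variation.

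If $O_i$ meets $\Lambda$, then (D) gives $\lambda(O_i\cap\Lambda)>0$. So the support of $\mu$ is $\Lambda$. By (B) and (C), along even $n$ we have
\begin{equation*}
\int(\varphi\circ f^{k_n})\,\psi\,d\mu\longrightarrow\mu(\varphi)\mu(\psi)
\end{equation*}
for all continuous $\varphi,\psi$, and hence for all $\varphi,\psi\in L^2(\mu)$. This excludes nonconstant eigenfunctions, so $\mu$ is weakly mixing. In particular, almost every point of $\Lambda$ lies in its basin.

An invariant probability measure $\nu$ on $\Lambda$ satisfies $\nu=\int E_{L_n}(f,x)\,d\nu(x)$. By (A) and (C), its distance from the convex set $\{c\delta_0+(1-c)\mu:0\le c\le1\}$ is at most a quantity which tends to $0$ with $n$. So $\nu$ belongs to this set. This proves (2) and (3) for any map which agrees with $f$ on $\Lambda$.

{\bf III. Constructing $F$ from $f$.} By \eqref{outside}, the functions $u_n$ stabilize near each point of $\C\setminus\Lambda$. Their limit $v$ is smooth, $f$-invariant and has no critical points. It takes values in $(a_\infty,\infty)$, and $U_n=\Lambda\cup\{v\le a_n\}$. Put $Y:=-\nabla v/|\nabla v|^2$.

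In the rest of the proof $n$ is even. By (A), (C) and continuity, there are intervals $G_n=[a_n',a_n]$ with $a_{n+1}<a_n'<a_n$ such that
\begin{equation}\label{good}
\sup\{d(E_{L_n}(f,x),\mu):v(x)\in G_n\}\longrightarrow0.
\end{equation}
Take a smooth locally finite partition of unity $(\chi_j)$ on $(a_\infty,1)$ with compact supports. We choose it so that for each $n$ one member $\chi_{j(n)}$ is supported in $G_n$ and equals $1$ on some nondegenerate interval. For positive numbers $\eps_j$ define
\begin{equation*}
s:=\sum_j\eps_j\chi_j,\qquad X:=\sum_j\eps_j\,(\chi_j\circ v)\,Y.
\end{equation*}
Each term of the second series is smooth, with compact support in $\Int\D\setminus\Lambda$. If the $\eps_j$ are small enough, the series converges in $C^\infty$ to an arbitrarily small vector field. This field vanishes to infinite order on $\Lambda$ and outside $\Int\D$.

Let $\phi$ be the time-one map of $X$ and put $F:=\phi\circ f$. Then $F=f$ on $\Lambda$, $F=R_\alpha$ outside $\D$, and $DF(0)=R_\alpha$. For $x\in\Int\D\setminus\Lambda$ we have $v(F^kx)=y(k)$, where
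\begin{equation*}
\dot y=-s(y),\qquad y(0)=v(x).
\end{equation*}
Since $s>0$ on $(a_\infty,1)$, the function $y$ decreases strictly to $a_\infty$. Hence $F(U_1)\subset\Int U_1$ and $\bigcap_kF^k(U_1)=\Lambda$, and every orbit in $\Int\D$ tends to $\Lambda$. This proves (1).

For (4) we decrease the $\eps_j$ twice. The support of each term of $X$ meets only finitely many $U_n$, and $U_n$ is forward invariant. So we can first make $X$ so small on each $U_n$ that \eqref{good} holds with $F$ in place of $f$, and still holds after any further decrease of the $\eps_j$.

Let $t_n$ be the time which $y$ needs to cross $G_n$. Let $t_n'$ be the time which it needs to cross the gap between $G_n$ and $G_{n+2}$. The times $t_n'$ do not depend on the numbers $\eps_{j(2)},\eps_{j(4)},\dots$, while $t_n\to\infty$ as $\eps_{j(n)}\to0$. We decrease these numbers so that
\begin{equation*}
t_n\ge n\,(t_n'+L_n+L_{n+2}+2).
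\end{equation*}

Let $x\in\Int\D\setminus\Lambda$. Cut the part of its orbit with $v\in G_n$ into consecutive blocks of length $L_n$. Suppose that at time $k$ the orbit has crossed $G_n$ but not $G_{n+2}$. The number of iterates up to time $k$ which are not in complete blocks is at most
\begin{equation*}
C(x)+L_{n+2}+\sum_{l\le n,\ l\text{ even}}(t_l'+L_l+2)=o\Bigl(\sum_{l\le n,\ l\text{ even}}t_l\Bigr)=o(k).
\end{equation*}
By \eqref{good}, the empirical measures of the complete blocks tend to $\mu$. Therefore $E_k(F,x)\to\mu$, which completes the proof of Theorem \ref{thm2}.\qed

\section{Proof of Theorem \ref{thm3}}\label{sec5}

Put $\Delta:=\{|z|\le3\}$. We call $(\Phi,W,\beta,f)$ a \emph{model} if:
\begin{itemize}
\item[(M1)] $\Phi$ is entire, $\Phi(0)=0$, and $\Phi'$ has no zeros;
\item[(M2)] $W\subset\D$ is a closed Jordan disc with $0\in\Int W$, which $\Phi$ maps homeomorphically onto $\D$;
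\item[(M3)] $f$ is holomorphic near $\Delta$, $f(0)=0$, and $\Phi\circ f=R_\beta\circ\Phi$.
\end{itemize}
In a model $f'(0)=e^{2\pi i\beta}$. By uniqueness of lifts through the local homeomorphism $\Phi$, we have $f=(\Phi|_W)^{-1}R_\beta\Phi$ on $W$. In particular, $f(W)=W$.

\begin{lemma}\label{model}
Let $(\Phi,W,\beta,f)$ be a model with $\beta$ rational, and let $\eps>0$. There are $\Phi^*$, $W^*\subset W$ and an open interval $I\ni\beta$ such that:
\begin{enumerate}
\item $W^*$ lies in the interior of an $\eps$-snake, and $\lambda(W\setminus W^*)<\eps$;
\item for every $\beta^*\in I$ there is a model $(\Phi^*,W^*,\beta^*,f^*)$ with $|f^*-f|<\eps$ on $\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Psi:=(\Phi|_W)^{-1}$, which has bounded derivative on $\D$. Apply Proposition \ref{snake} with $a=1$, with $b$ close to $1$, and with $q$ a large multiple of the denominator of $\beta$. We obtain a Jordan disc $U=T_Ng_q(D(b))\subset\Int\D$, invariant under $R_{1/q}$, such that $\Psi(U)$ is an $\eps$-snake and $\lambda(W\setminus\Psi(U))<\eps/2$.

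Let $\psi\colon\Int U\to\Int\D$ be a Riemann map with $\psi(0)=0$. By uniqueness it commutes with $R_{1/q}$, so a branch of $\log\psi'$ is $R_{1/q}$-invariant. By Runge's theorem there are polynomials $P_j$ which converge to $\log\psi'$ locally uniformly on $\Int U$. After averaging we may assume that they are $R_{1/q}$-invariant. The entire functions
\begin{equation*}
\psi_j(z):=\int_0^ze^{P_j(w)}\,dw
\end{equation*}
have no critical points and commute with $R_{1/q}$, and $\psi_j\circ\psi^{-1}\to\id$ locally uniformly on $\Int\D$.

Fix $\rho<1$ close to $1$. For large $j$ there is a closed Jordan disc $U'\subset\Int U$ which contains $\psi^{-1}(\{|z|\le2\rho-1\})$ and is mapped by $\psi_j$ homeomorphically onto $\{|z|\le\rho\}$. Put
\begin{equation*}
\Phi^*:=\rho^{-1}\,\psi_j\circ\Phi,\qquad W^*:=\Psi(U').
\end{equation*}
These satisfy (M1) and (M2). They satisfy (1) if $\rho$ is close enough to $1$.

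Since $\psi_j$ commutes with $R_\beta$, we have $\Phi^*\circ f=R_\beta\circ\Phi^*$. The map $\Phi^*$ has no critical points and $\Delta$ is compact. So for $\beta^*$ near $\beta$ and $z$ near $\Delta$, the equation
\begin{equation*}
\Phi^*(w)=R_{\beta^*}\Phi^*(z)
\end{equation*}
has a unique solution $w=f^*(z)$ close to $f(z)$. This solution is holomorphic in $z$ and vanishes at $0$. It tends to $f$ uniformly on $\Delta$ as $\beta^*\to\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
It suffices to find a residual set of $\alpha$ for each fixed $\eps<1/2$, and then intersect countably many such sets with the irrationals. We use the Banach--Mazur game, in which an opponent and we alternately choose nested open intervals. If we can force their common point to lie in a given set, then that set is residual \cite[Chapter 6]{Ox}.

In the opponent's first interval choose a rational $\beta_0$, and start with the model $(\id,\D,\beta_0,R_{\beta_0})$. Suppose that $(\Phi_{n-1},W_{n-1},\beta_{n-1},f_{n-1})$ has been chosen. Apply Lemma \ref{model} with a small $\eps_n<1/n$ to get $\Phi_n$, $W_n$ and $I$. Our move is a subinterval of $I$ around $\beta_{n-1}$, of length less than $\eps_n$, whose closure lies in the opponent's last interval.

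In the opponent's reply choose a rational $\beta_n$, and let $f_n$ be the map given by the lemma. We take the denominator of $\beta_n$ so large that every $f_n$-orbit in $\partial W_n$ is $1/n$-dense in $\partial W_n$. By Lemma \ref{top}(1), these finite orbits are $2/n$-dense in $W_n$. Hence there is $\eta_n>0$ with the following property.
\begin{itemize}
\item[($*$)] Suppose that $|f-f_n|<\eta_n$ on $\Delta$ and $d(x,\partial W_n)<\eta_n$. Then some initial segment of the $f$-orbit of $x$ is defined and comes within $3/n$ of every point of $W_n$.
\end{itemize}

Choose the $\eps_n$ so small that $f_n$ converges uniformly on $\Delta$ to a map $f$ with $|f-f_n|<\eta_n$ for all $n$. Put $\Lambda:=\bigcap_nW_n$ and $\alpha:=\lim\beta_n$, the common point of the intervals. We also require that $|f-R_\alpha|<\eps$ on $\Delta$, that $\lambda(\Lambda)>1-\eps$, and that
\begin{equation}\label{collar}
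\lambda(W_n\setminus\Lambda)<\lambda\{x\in W_n:d(x,\partial W_n)<\eta_n\}\quad\text{for all }n\ge1.
\end{equation}

The map $f$ is holomorphic on $\Int\Delta$, with $f(0)=0$ and $f'(0)=e^{2\pi i\alpha}$. Cauchy's estimate gives $|f'-e^{2\pi i\alpha}|<1/2$ on $\{|z|<2\}$, so $f$ is injective there. By Lemma \ref{top}(2), $\Lambda$ is a pseudo-arc. Since $f_n(W_n)=W_n$ and $W_n\to\Lambda$ in the Hausdorff metric, $f(\Lambda)=\Lambda$. By \eqref{collar} and ($*$), the set $\Lambda$ contains a $3/n$-dense orbit for each $n$. So $f$ is transitive on $\Lambda$.

Let $K\ni0$ be an invariant continuum which is not contained in $\Lambda$. Being connected, it meets $\partial W_n$ for all large $n$. By ($*$) it comes within $3/n$ of every point of $\Lambda$, so $K\supset\Lambda$. Thus all small invariant continua through $0$ are subcontinua of $\Lambda$. If they are nondegenerate, they are pseudo-arcs by Lemma \ref{top}(2). In particular there are no small invariant discs around $0$, so $f$ is not linearizable.
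\end{proof}

\section{Consequences for surface diffeomorphisms}\label{sec6}

The attractors of Theorem \ref{thm2} can be created by arbitrarily small perturbations of the identity. This makes them locally dense in smooth dynamics. A \emph{periodic spot} of a surface diffeomorphism is an open disc of periodic points, all with the same minimal period. Turaev proved that diffeomorphisms with periodic spots are $C^r$-dense, $r\ge2$, in a nonempty open set of surface diffeomorphisms, the absolute Newhouse domain \cite{Tu}.

\begin{corollary}
Let $G$ be a $C^r$ surface diffeomorphism, $1\le r\le\infty$, with a periodic spot. Then $G$ is a $C^r$ limit of diffeomorphisms having a transitive attractor which is a finite union of disjoint pseudo-arcs and which supports a physical measure. In particular, for $r\ge2$ such diffeomorphisms are dense in the absolute Newhouse domain.
\end{corollary}

\begin{proof}
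Let $k$ be the period of the spot. Choose a small coordinate disc in the spot, identified with $D(3)$, whose first $k$ images under $G$ are pairwise disjoint. Take a Liouville number $\alpha$ close to $0$, and take $F$ from Theorem \ref{thm2} close to $R_\alpha$.

Outside $\D$ replace $F$ by $(\theta,u)\mapsto(\theta+\alpha\chi(u),u)$, where $\chi$ is a fixed smooth function equal to $1$ near $[0,1]$ and to $0$ on $[2,\infty)$. The resulting map $\tilde F$ extends by the identity to the surface, and it is as close to the identity as we like. The $k$-th iterate of $G\circ\tilde F$ equals $F$ on $\D$. So $\bigcup_{j<k}G^j(\Lambda)$ is the required attractor, and $\frac1k\sum_{j<k}G^j_*\mu$ is its physical measure.
\end{proof}

\begin{remark}
In Theorems \ref{thm1} and \ref{thm2} the Liouville condition entered only through Lemma \ref{liou}. Hence, for $k\ge1$, both theorems hold in the class $C^k$ for every irrational $\alpha$ with $\liminf_{q\to\infty}q^k\|q\alpha\|=0$. For $k=1$ this covers almost every $\alpha$.
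\end{remark}

Let us compare our attractors with those of \cite{BCOT,CO}. In both cases a pseudo-arc carries a weakly mixing physical measure of zero entropy. There the measure coexists with infinite topological entropy and a dense set of periodic points. Here the only other ergodic measure sits at a single fixed point, and Corollary \ref{cor} shows that in a smooth system the topological entropy has to disappear. We do not know whether a pseudo-arc attractor of a $C^1$ diffeomorphism can have positive entropy, or whether a transitive pseudo-arc can be an attractor of a real-analytic diffeomorphism.

\end{document}
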